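\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Willmore Flow in the Energy Class]{Well-Posedness of the Willmore Flow in the Energy Class and Fourth Order Flows of Reifenberg Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every Lipschitz $W^{2,2}$ immersion of a closed surface, whatever its genus, codimension, and energy, is the initial datum of exactly one smooth Willmore flow whose energy does not exceed the initial energy. The proof rests on a well-posedness theorem for fourth order flows of Reifenberg flat sets, which also shows that such a flow is asymptotically self-expanding when the initial set is asymptotic to a cone.
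\end{abstract}

\maketitle

\section{Introduction}

A \textbf{fourth order flow}, or simply a flow, is a smooth family of complete immersions $F_t=F(\cdot,t)$ of an $n$-manifold $M$ into $\R^N$, or into a flat $N$-manifold, such that
\begin{equation}\label{flow}
\partial_tF=\vec V:=-\triangle^{\perp}\vec H+Q(A).
\end{equation}
Here $A$ is the second fundamental form, $\vec H$ is its trace, and $Q(A)$ is a fixed linear combination of normal-valued contractions of $A\otimes A\otimes A$. The equation is invariant under the rescaling $\lambda^{-1}F(\cdot,\lambda^4t)$. The choice $Q=0$ gives \textbf{surface diffusion}. For $n=2$, the choice $Q(A)=-g^{ik}g^{jl}A^\circ_{ij}\langle A^\circ_{kl},\vec H\rangle$, with $A^\circ$ the trace-free part of $A$, gives the \textbf{Willmore flow}. On a closed surface the latter decreases the Willmore energy:
\begin{equation}\label{energy}
\W(f)=\frac14\int_M|\vec H|^2\,d\mu,\qquad \frac{d}{dt}\W(F_t)=-\frac12\int_M|\vec V|^2\,d\mu .
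\end{equation}

The energy is defined well beyond the smooth category. Let $M$ be a closed connected surface with a fixed smooth metric. A \textbf{weak immersion} is a map $f\in W^{2,2}\cap W^{1,\infty}(M,\R^N)$ for which $|df(\xi)|\geq\Lambda^{-1}|\xi|$ almost everywhere, for some constant $\Lambda$. This class, which is critical for scaling, is the usual setting of the variational theory of $\W$ (cf. \cite{KuL}, \cite{Ri}).

Our purpose is to solve the Cauchy problem for the Willmore flow in this class. For smooth data, Kuwert and Sch\"atzle \cite{KS1} bounded the lifespan from below in terms of the concentration of $|A|^2$. Palmurella and Rivi\`ere \cite{PR1} treated weak immersions of the sphere in $\R^3$ under a smallness assumption on the energy. In \cite{PR2} they estimated the lifespan of smooth solutions by quantities that make sense for all weak immersions, with a view to defining the flow for such data. Estimates of this kind produce subsequential limits of approximating flows. To the best of our knowledge it has remained open whether these limits are independent of the approximation, and whether the solution is unique.

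We say that a flow $\{f_t\}_{0<t\leq T}$ \textbf{attains} $f_0$ if $f_t\circ\varphi_t\to f_0$ uniformly as $t\to0$ for some diffeomorphisms $\varphi_t$ of $M$.

\begin{thm}\label{main}
Let $f_0:M\to\R^N$ be a weak immersion of a closed connected surface.
\begin{enumerate}
\item There is a smooth Willmore flow $\{f_t\}_{0<t\leq T}$ that attains $f_0$ and satisfies $\W(f_t)\nearrow\W(f_0)$ as $t\searrow0$.
\item Let $\{\tilde f_t\}_{0<t\leq\tilde T}$ be any smooth Willmore flow of $M$ that attains $f_0$. Suppose that
\[
\lim_{t\to0}\W(\tilde f_t)\leq\W(f_0),\qquad\text{or}\qquad N=3\ \text{ and }\ \lim_{t\to0}\W(\tilde f_t)<\W(f_0)+4\pi .
\]
Then $\tilde f_t$ is a reparametrization of $f_t$ for every $t\leq\min\{T,\tilde T\}$.
\item If weak immersions $g_i$ converge uniformly to $f_0$ and $\W(g_i)\to\W(f_0)$, then their flows exist on $(0,T]$ for large $i$. At each time $t\in(0,T]$ they converge smoothly to $f_t$, up to reparametrization.
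\end{enumerate}
\end{thm}

No curvature bound is imposed on $\tilde f_t$. The two alternatives in (2) are the counterparts of the theorems of Freire \cite{F} and Rupflin \cite{Ru} for the harmonic map flow of surfaces. Combining Theorem \ref{main} with \cite{KS2}, we see that every weak immersion $S^2\to\R^3$ with $\W\leq8\pi$ flows for all time and converges to a round sphere. We do not treat branch points, and we do not know whether the constant $4\pi$ is optimal.

The initial surface enters the proof through one property, which involves no derivatives. Let $\U$ be a flat Riemannian $N$-manifold, possibly incomplete. We allow $\U\neq\R^N$ only in order to separate the sheets of an immersion. A nonempty closed set $X\subset\U$ is \textbf{$(\epsilon,R)$-flat} if for every $x\in X$ the exponential map identifies $B_{2R}(x)$ isometrically with a Euclidean ball of radius $2R$, and for every $0<r\leq R$ there is an $n$-plane $P\ni x$ with
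\begin{equation}\label{flat}
\sup_{X\cap B_r(x)}\dist(\cdot,P)\leq\epsilon r,\qquad \sup_{P\cap B_r(x)}\dist(\cdot,X)\leq\epsilon r .
\end{equation}
This is Reifenberg's condition \cite{R}. It holds for graphs with small Lipschitz constant. It also holds for slowly turning spirals, and for snowflakes of Hausdorff dimension greater than $n$. We write $d_H$ for the Hausdorff distance.

\begin{thm}\label{reif}
There are positive constants $\epsilon_0,\kappa,c,C,C_k$, depending only on $n,N,Q$, for which the following holds. Let $X$ be $(\epsilon,R)$-flat with $\epsilon\leq\epsilon_0$ and $0<R\leq\infty$, and put $T=(cR)^4$.
\begin{enumerate}
\item There is a flow of embedded submanifolds $\{\Sigma_t\}_{0<t\leq T}$ with
\begin{equation}\label{est}
d_H(\Sigma_t,X)\leq C\epsilon\,t^{\frac14},\qquad|\nabla^kA|\leq C_k\epsilon\,t^{-\frac{k+1}4}\quad\forall\,k\geq0 .
\end{equation}
If $X$ is a smooth closed submanifold, this is the classical solution.
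\item If $F$ is a flow on $(0,T']$, $T'\leq T$, with $d_H(F_t(M),X)\to0$ as $t\to0$ and $\sum_{k=0}^2t^{\frac{k+1}4}|\nabla^kA|\leq\kappa$, then $F_t(M)=\Sigma_t$.
\item If $X'$ is also $(\epsilon,R)$-flat and $h=d_H(X,X')$, then the corresponding flows satisfy
\[
d_H(\Sigma_t,\Sigma'_t)\leq C\big(h+h^{\frac12}t^{\frac18}\big).
\]
For fixed $t>0$, $\Sigma_t'$ converges smoothly to $\Sigma_t$ as $h\to0$.
\end{enumerate}
\end{thm}

The method comes from Guo's work \cite{G} on mean curvature flow with a conical end. There a small entropy assumption yields $|A|\leq\kappa t^{-1/2}$. The deviation of one flow from another is governed by the operator $\partial_t-\triangle-|A|^2$, so it grows essentially no faster than $t^{\kappa^2}$. For $\kappa^2<\frac12$ this is slower than the length scale $t^{1/2}$. Guo calls this the ``approaching property'' and uses it as $t\to\infty$. We use it as $t\to0$: a deviation that is $O(t^{1/4})$ and grows no faster than $t^{1/8}$ must vanish.

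The tools behind both estimates in \cite{G}, White's regularity theorem and the maximum principle, are unavailable for Eq. (\ref{flow}). We replace them by one linear estimate (Lemma \ref{linear}). Applied to the deviation of a flow from a plane, it gives the curvature bound. Applied to two flows, it gives the approaching property. Letting $t\to\infty$ then gives a fourth order counterpart of the convergence theorem of \cite{G}, with no regularity required of the cone.

\begin{thm}\label{selfsim}
Let $X\subset\R^N$ be $(\epsilon_0,\infty)$-flat, and suppose that $\lambda^{-1}X$ converges locally in the Hausdorff sense to a closed cone $\mathcal C$ as $\lambda\to\infty$. Then the flow of $\mathcal C$ has the form $t^{1/4}\Gamma$, and the flow of $X$ satisfies
\[
t^{-\frac14}\Sigma_t\overset{C^\infty_{loc}}{\longrightarrow}\Gamma\quad\text{as }t\to\infty .
\]
If $h=d_H(X,\mathcal C)$ is finite, then $d_H(t^{-1/4}\Sigma_t,\Gamma)\leq C(h^4/t)^{1/8}$ for $t\geq h^4$.
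\end{thm}

The closest precedent of Theorem \ref{reif} is due to Hershkovits \cite{H1}, \cite{H2}, who proved existence and uniqueness for the mean curvature flow of Reifenberg sets. We follow his scheme of smoothing the set at every scale and comparing the resulting flows, which he carries out with the maximum principle. For fourth order flows, Koch and Lamm \cite{KL} treated entire graphs with small Lipschitz constant. Du and Yip \cite{DY} studied the stability of self-similar solutions in that class, and LeCrone, Shao, and Simonett \cite{LSS} treated uniformly $C^{1,\alpha}$ hypersurfaces.

The plan of the paper is as follows. Section \ref{S2} proves the curvature estimate and Section \ref{S3} the approaching property. Section \ref{S4} shows that weak immersions close to $f_0$ are uniformly flat. The three theorems are proved in Section \ref{S5}.

\section{Regularity of Tame Flows}\label{S2}

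The main result of this section is Proposition \ref{apriori}, which plays the role that White's regularity theorem has in \cite{G}. In Sections \ref{S2} and \ref{S3}, the constants $C$ and $C_k$ depend only on $n,N,Q$ (and $k$), and may change from line to line. We write $\Sigma_t=F_t(M)$.

For the graph of a map $u$ with values in $\R^{N-n}$, Eq. (\ref{flow}) becomes, up to tangential motion,
\begin{equation}\label{graph}
\partial_tu=-g^{ij}g^{kl}\partial_{ijkl}u+G(Du,D^2u,D^3u),\qquad g_{ij}=\delta_{ij}+\partial_iu\cdot\partial_ju .
\end{equation}
The function $G$ is smooth, with $G(0)=0$ and $DG(0)=0$. Let $u$ and $\tilde u$ be two solutions whose spatial derivatives of orders $0$ to $4$ are bounded by $\theta\leq1$. The choice $\tilde u=0$ is allowed. By the mean value theorem, $w=u-\tilde u$ solves a linear system
\begin{equation}\label{diff}
\partial_tw+\triangle^2w=\sum_{k=1}^4b_k\cdot D^kw,\qquad|b_k|\leq C\theta,
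\end{equation}
whose principal part is scalar and uniformly parabolic.

Since $\partial_tu$ and $D^4u$ are bounded, interpolation shows that $Du$, $D^2u$, $D^3u$ are H\"older continuous in space and time. The interior Schauder estimates \cite{So}, applied repeatedly to Eq. (\ref{graph}), then bound all derivatives of $u$ and $\tilde u$, and hence of the $b_k$. Applying them to Eq. (\ref{diff}) gives
\begin{equation}\label{schauder}
\|w\|_{C^k(B^n_1\times[\frac34,1])}\leq C_k\sup_{B^n_2\times[\frac12,1]}|w| .
\end{equation}

The next lemma is the substitute for the maximum principle. It is proved by reduction to a Liouville theorem, in the manner of \cite{Si3}.

\begin{lem}\label{linear}
There are constants $K,L\geq2$ and $\eta>0$ such that every smooth map $w:B^n_L\times[K^{-1},1]\to\R^{N-n}$ with
\[
|\partial_tw+\triangle^2w|\leq\eta\sum_{k=1}^4|D^kw|,\qquad|w(y,t)|\leq t^{\frac18},
\]
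satisfies $|w(\cdot,1)|\leq\frac14$ on $B_1^n$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $w_i$ with $K_i,L_i\to\infty$ and $\eta_i\to0$. Fix $p>n+4$. For small $\eta_i$, the right side of the differential inequality is absorbed in the interior $L^p$ estimate for $\partial_t+\triangle^2$ (cf. \cite{So}). Hence $\partial_tw_i$ and $D^kw_i$, $k\leq4$, are bounded in $L^p$ on every compact subset of $\R^n\times(0,1]$.

A subsequence converges locally uniformly to a solution of $\partial_tw+\triangle^2w=0$ on $\R^n\times(0,1]$ with $|w|\leq t^{1/8}$ and $w(\cdot,1)\not\equiv0$. As $w$ is bounded, $w(\cdot,1)$ is the convolution of $w(\cdot,s)$ with the biharmonic heat kernel at time $1-s$. The $L^1$ norm of this kernel does not depend on time. So $|w(\cdot,1)|\leq Cs^{1/8}$ for every $s\in(0,1)$, a contradiction.
\end{proof}

We fix $K,L,\eta$ from now on. We also fix $\theta\leq\frac14K^{-1/4}$ so small that $|b_k|\leq\eta$ in (\ref{diff}).

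\begin{defn}
A flow is \textit{$\delta$-tame over $X$} on an interval $I\subset(0,\infty)$ if
\[
d_H(\Sigma_t,X)\leq\delta t^{\frac14},\qquad\sum_{k=0}^2t^{\frac{k+1}4}|\nabla^kA|\leq\delta\qquad\forall\,t\in I .
\]
\end{defn}

The manifold $M$ may be disconnected, and $F_t$ need not be injective. Thus the disjoint union of two $\delta$-tame flows over $X$ is $\delta$-tame over $X$. Tameness is invariant under rescaling, so it suffices to describe such flows at unit scale.

\begin{lem}\label{sheets}
There is a constant $0<\delta\leq\frac14$ for which the following holds. Let $X$ be $(\epsilon,R)$-flat with $\epsilon\leq\delta$ and $R\geq8L$, and let $F$ be a flow on $[K^{-1},1]$ that is $\delta$-tame over $X$. Given $x\in X$, choose coordinates in which $x=0$ and the plane in (\ref{flat}) for $r=8L$ is $\R^n\times\{0\}$. Put $Z=B^n_{2L}\times B_1^{N-n}$.

Then $F^{-1}(Z)\subset M\times[K^{-1},1]$ is nonempty. Each of its components parametrizes bijectively the graph of a solution $u$ of Eq. (\ref{graph}) on $B_{2L}^n\times[K^{-1},1]$, with $|D^ku|\leq\theta$ for $0\leq k\leq4$ and
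\begin{equation}\label{slab}
|u(\cdot,t)|\leq d_H(\Sigma_t,X)+8L\epsilon .
\end{equation}
\end{lem}

\begin{proof}
Write $y=(y^\top,y^\perp)\in\R^n\times\R^{N-n}$. The set $F^{-1}(Z)$ is nonempty because $\dist(x,\Sigma_t)\leq\delta$. Every point of $\Sigma_t\cap B_{7L}$ is within $d_H(\Sigma_t,X)$ of $X\cap B_{8L}$, so it lies in the slab
\[
|y^\perp|\leq d_H(\Sigma_t,X)+8L\epsilon\leq9L\delta .
\]
Suppose that $F(p,t)\in Z$. A unit speed geodesic of length one issuing from $p$ stays in this slab, and its acceleration in $\R^N$ is at most $\delta K^{1/4}$. By Taylor's formula, its initial velocity $e$ satisfies $|e^\perp|\leq18L\delta+\delta K^{1/4}$. For small $\delta$, the map
\[
F^{-1}(Z)\to B^n_{2L}\times[K^{-1},1],\qquad(p,t)\mapsto(F(p,t)^\top,t),
\]
is therefore a local diffeomorphism.

Smooth paths lift under this map. Indeed, the slab keeps a lift away from $\{|y^\perp|=1\}$. The lift has finite length because $\vec V$ is bounded, and the induced metrics, which evolve by $-2\langle\vec V,A\rangle$, are complete and uniformly equivalent. Hence the map is a covering of a simply connected space, and each component is a graph. We have already bounded $u$ and $Du$. The bounds on $A,\nabla A,\nabla^2A$ give $|D^ku|\leq C\delta$ for $k=2,3,4$, and we choose $\delta$ so that all these bounds are at most $\theta$.
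\end{proof}

We fix this $\delta$, and call the functions $u$ the \textbf{sheets} of the flow at $x$. The following estimate says that a tame flow is as flat as the set it comes from.

\begin{prop}\label{apriori}
Let $X$ be $(\epsilon,R)$-flat with $\epsilon\leq\delta$. If $F$ is $\delta$-tame over $X$ on $(0,T']$, where $T'\leq(R/8L)^4$, then (\ref{est}) holds on $(0,T']$.
\end{prop}

\begin{proof}
Put $m=\sup_{0<t\leq T'}t^{-1/4}d_H(\Sigma_t,X)$, so that $m\leq\delta$. Fix a time in $(0,T']$ and rescale it to $1$. By (\ref{slab}), every sheet satisfies
\[
|u(\cdot,t)|\leq mt^{\frac14}+8L\epsilon\leq\big(m+8LK^{\frac18}\epsilon\big)t^{\frac18},\qquad K^{-1}\leq t\leq1 .
\]
Lemma \ref{linear}, applied to a constant multiple of $u$, gives $|u(\cdot,1)|\leq\frac m4+C\epsilon$ on $B_1^n$.

It follows that each $x\in X$ is within $\frac m4+C\epsilon$ of $\Sigma_1$. Conversely, each point of $\Sigma_1$ is within $\delta$ of some $x\in X$, so it has the form $(y,u(y,1))$ for a sheet $u$ at $x$ and some $y\in B_1^n$. By (\ref{flat}), its distance to $X$ is at most $|u(y,1)|+8L\epsilon$. Taking the supremum over times, we obtain $m\leq\frac m4+C\epsilon$, and so $m\leq C\epsilon$.

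Now (\ref{slab}) gives $|u|\leq C\epsilon$ for every sheet. The curvature estimates follow from (\ref{schauder}) with $\tilde u=0$.
\end{proof}

We close the section with the classical smoothing of a Reifenberg set at a given scale (cf. \cite{R}, \cite{H2}). We include the construction to make clear that it is local.

\begin{lem}\label{smoothing}
Let $X$ be $(\epsilon,R)$-flat with $\epsilon$ sufficiently small, and let $0<r\leq R/10$. Then there is a smooth $(C\epsilon,R/2)$-flat submanifold $X^r$ with $d_H(X^r,X)\leq C\epsilon r$ and $|\nabla^kA_{X^r}|\leq C_k\epsilon r^{-k-1}$.
\end{lem}

\begin{proof}
Rescale so that $r=1$. Let $\{x_j\}$ be a maximal $1$-separated subset of $X$. On the $2$-neighborhood of $X$, take a partition of unity $\{\phi_j\}$ subordinate to the balls $B_4(x_j)$, with uniformly bounded derivatives of each order. Let $E_j$ be the orthogonal projection onto the normal space of the plane in (\ref{flat}) for $B_1(x_j)$. Let $E(y)$ be the spectral projection of $\sum_j\phi_j(y)E_j$ for the eigenvalues greater than $\frac12$. Define
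\[
\Psi(y)=E(y)\sum_j\phi_j(y)(y-x_j),\qquad X^1=\{y:\dist(y,X)<1,\ \Psi(y)=0\}.
\]
These expressions are computed in Euclidean balls and do not depend on the choice of Euclidean coordinates.

Fix $x\in X$ as the origin, and let $E_0$ be the normal projection of the plane for $B_{10}(x)$. By (\ref{flat}), $|E_j-E_0|+|E_0x_j|\leq C\epsilon$ whenever $x_j\in B_6(x)$. Hence, on $B_2(x)$, the functions $E-E_0$ and $E_0\Psi(y)-E_0y$ have $C^k$ norms at most $C_k\epsilon$. Since $E_0$ is injective on the range of $E(y)$, the equation $\Psi=0$ is equivalent to $E_0\Psi=0$. By the implicit function theorem, $X^1\cap(B_1^n\times B_1^{N-n})$ is a graph over $B_1^n$ with $C^k$ norm at most $C_k\epsilon$.

This gives the two estimates, and the flatness of $X^1$ at scales below $\frac12$. At larger scales flatness is inherited from $X$.
\end{proof}

\section{Approaching Property}\label{S3}

In this section we show that the sheets of a tame flow separate more slowly than the length scale grows (Theorem \ref{approach}). We then deduce uniqueness (Corollary \ref{two}) and a lifespan estimate for smooth data (Proposition \ref{smoothdata}).

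Let $\mathcal B_t(q)\subset M$ be the ball of radius $t^{1/4}$ about $q$ in the metric induced by $F_t$. The \textbf{deviation} of the flow is
\[
\omega(t)=\sup\Big\{\dist\big(F_t(p),F_t(\mathcal B_t(q))\big):\ p,q\in M,\ \dist(F_t(p),F_t(q))\leq\tfrac12t^{\frac14}\Big\}.
\]
It scales like a length, and trivially $\omega(t)\leq t^{1/4}$.

\begin{thm}\label{approach}
Let $X$ be $(\epsilon,R)$-flat with $\epsilon\leq\delta$. If $F$ is $\delta$-tame over $X$ on $[s,T']$, where $0<s<T'\leq(R/8L)^4$, then
\[
\omega(t)\leq(Ks)^{\frac18}\,t^{\frac18}\qquad\forall\,t\in[s,T'] .
\]
\end{thm}

\begin{proof}
We claim that for every $t_0\in[Ks,T']$,
\begin{equation}\label{step}
t_0^{-\frac18}\omega(t_0)\leq\frac12\sup_{t_0/K\leq t\leq t_0}t^{-\frac18}\omega(t).
\end{equation}
Rescale so that $t_0=1$, and denote the supremum by $m$.

Let $u,\tilde u$ be two sheets at a point $x\in X$. Fix $y\in B_L^n$ and $t\in[K^{-1},1]$, and let $p,q\in M$ be the points of these sheets above $y$. Their images are at distance at most $2\theta\leq\frac12t^{1/4}$. The set $F_t(\mathcal B_t(q))$ lies in the graph of $\tilde u(\cdot,t)$, which is $1$-Lipschitz. Consequently
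\begin{equation}\label{vertical}
|u-\tilde u|(y,t)\leq2\omega(t)\leq2m\,t^{\frac18}.
\end{equation}
By Eq. (\ref{diff}) and Lemma \ref{linear}, $|u-\tilde u|(\cdot,1)\leq\frac m2$ on $B_1^n$.

Now let $p,q$ be any pair in the definition of $\omega(1)$. Choose $x\in X$ within $\delta$ of $F_1(p)$. Then $p$ and $q$ lie on sheets $u$ and $\tilde u$ at $x$, above points $y,y'\in B_1^n$ with $|y-y'|\leq\frac12$. The point of $\tilde u$ above $y$ belongs to $\mathcal B_1(q)$, and its distance from $F_1(p)$ is $|u-\tilde u|(y,1)\leq\frac m2$. This proves (\ref{step}).

Finally, $m^*=\sup_{s\leq t\leq T'}t^{-1/8}\omega(t)$ is finite. Using $\omega(t)\leq t^{1/4}$ for $t\leq Ks$ and (\ref{step}) for $t\geq Ks$, we get $m^*\leq\max\{(Ks)^{1/8},m^*/2\}$. The theorem follows.
\end{proof}

To compare two flows, we apply the theorem to their disjoint union.

\begin{cor}\label{two}
Let $X,s,T'$ be as in Theorem \ref{approach}, and let $F,\tilde F$ be $\delta$-tame over $X$ on $[s,T']$.
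\begin{enumerate}
\item We have $d_H(\Sigma_t,\tilde\Sigma_t)\leq C(st)^{1/8}$ for $t\in[s,T']$.
\item If a time $t\in[Ks,T']$ is rescaled to $1$, then any two sheets of $F$ or $\tilde F$ at the same point differ by at most $C_k(s/t)^{1/8}$ in $C^k(B_1^n\times[\frac34,1])$.
\item If both flows are $\delta$-tame over $X$ on $(0,T']$, then $\Sigma_t=\tilde\Sigma_t$, and this set is an embedded submanifold.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\omega$ be the deviation of the disjoint union. Each point of one flow is within $2\delta t^{1/4}\leq\frac12t^{1/4}$ of a point of the other, so $d_H(\Sigma_t,\tilde\Sigma_t)\leq\omega(t)$. This gives (1). Part (2) follows from (\ref{vertical}) and (\ref{schauder}). Letting $s\to0$, we see that all sheets at a given point coincide, which gives (3).
\end{proof}

Next we need the standard short time existence theorem. Suppose that a complete immersion satisfies $|\nabla^kA|\leq a_k$ for all $k$, and that the balls of radius $\rho$ about its points are Euclidean. Then a flow starts from it on some interval $[0,\tau]$. The time $\tau$, and bounds for each $\nabla^kA$ on this interval, depend only on $\rho$ and the $a_k$. For closed $M$ the solution is unique. This is proved by writing the flow as a normal graph. The result is a quasilinear system with scalar principal part, to which Schauder theory and the contraction principle apply in uniform charts (cf. \cite{So}, \cite{KS1}, \cite{LSS}).

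\begin{prop}\label{smoothdata}
There is a constant $\epsilon_1>0$ for which the following holds. Let $X$ be a smooth $(\epsilon,R)$-flat submanifold with $\epsilon\leq\epsilon_1$, on which each $\nabla^kA$ is bounded. Then a flow of embeddings starts from the inclusion of $X$ and exists up to time $(R/8L)^4$. It satisfies (\ref{est}) and is $\frac\delta2$-tame over $X$.
\end{prop}

\begin{proof}
Choose $\epsilon_1\leq\delta$ so small that the conclusion of Proposition \ref{apriori} implies $\frac\delta2$-tameness. The short time solution has bounded velocity and bounded $\nabla^kA$, so it is $\delta$-tame on some interval $(0,t_0]$.

Suppose that it has been extended as a $\delta$-tame flow to $(0,t_1]$, where $t_0\leq t_1<(R/8L)^4$. By Proposition \ref{apriori} it is $\frac\delta2$-tame, and its slice at time $t_1$ has bounds on all $\nabla^kA$ that are independent of $t_1$. The flow therefore continues with uniform bounds for a time independent of $t_1$. The quantities in the definition of tameness are then uniformly Lipschitz in time. So the flow remains $\delta$-tame for a further time that is also independent of $t_1$. Repeating this step, we reach $(R/8L)^4$.

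By Corollary \ref{two}, the images $\Sigma_t$ are embedded submanifolds, and each trajectory $t\mapsto F_t(p)$ follows their normal velocity. Two trajectories that meet at a positive time therefore agree at all positive times, and hence at $t=0$. Thus each $F_t$ is injective.
\end{proof}

\section{Flatness of Weak Immersions}\label{S4}

Throughout this section $n=2$ and $M$ is closed and connected. We first turn a weak immersion into a flat subset of a flat manifold (Lemma \ref{lift}). We then show that flatness persists under uniform perturbations that raise the energy only slightly (Corollary \ref{uniform}). The link between Willmore energy and Reifenberg flatness is well known (cf. \cite{Si2}, \cite{T}, \cite{Z}); we prove the form that we need.

\begin{lem}\label{lift}
Let $f:M\to\R^N$ be a weak immersion.
\begin{enumerate}
\item There are smooth immersions $g_i$ that converge uniformly to $f$ with $\W(g_i)\to\W(f)$.
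\item There are a flat manifold $\U$, a local isometry $\Pi:\U\to\R^N$, and a continuous injective map $\hat f:M\to\U$ with $\Pi\circ\hat f=f$.
\item For any such lift and any $\epsilon>0$, the set $\hat f(M)$ is $(\epsilon,R)$-flat for some $R>0$.
\end{enumerate}
\end{lem}

\begin{proof}
We work in a finite atlas. Let $\ell_{p,r}$ be the mean of $Df$ over $B_r(p)$. By the boundedness of $Df$ and the Poincar\'e inequality,
\[
r^{-2}\int_{B_r(p)}|Df-\ell_{p,r}|^4\leq Cr^{-2}\int_{B_r(p)}|Df-\ell_{p,r}|^2\leq C\int_{B_r(p)}|D^2f|^2 .
\]
The right side tends to zero as $r\to0$, uniformly in $p$. Hence the linear maps $\ell_{p,r}$ are uniformly nondegenerate for small $r$. Morrey's inequality gives
\begin{equation}\label{affine}
|f(q)-f(p)-\ell_{p,r}(q-p)|\leq o(1)\,r\qquad\forall\,q\in B_r(p).
\end{equation}

For (1), mollify $f$ at scale $1/i$ in the charts and patch with a partition of unity. The differential of the resulting map $g_i$ at $p$ differs from $\ell_{p,1/i}$ by $o(1)$. So the $g_i$ are uniformly Lipschitz, uniformly nondegenerate immersions. They converge to $f$ in $W^{2,2}$, and so $\W(g_i)\to\W(f)$.

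For (2), let $d$ be the distance on $M$. By (\ref{affine}) with $r=2|q-p|$, there are $r_0,\Lambda>0$ such that $d(p,q)\leq\Lambda|f(p)-f(q)|$ whenever $d(p,q)<2r_0$. Put $\rho=r_0/(4\Lambda)$. On the set
\[
\{(p,y)\in M\times\R^N:|y-f(p)|<\rho\},
\]
identify $(p,y)$ with $(q,y)$ if $d(p,q)<r_0$. In that case $d(p,q)<2\Lambda\rho=r_0/2$, so the relation is transitive. Let $\U$ be the quotient, and set $\Pi[p,y]=y$ and $\hat f(p)=[p,f(p)]$.

The sets $\U_p=\{[p,y]:|y-f(p)|<\rho\}$ serve as charts. Two of them are glued along the intersection of the corresponding balls if $d(p,q)<r_0$, and are disjoint otherwise. So $\U$ is Hausdorff and flat. The map $\hat f$ is injective by the choice of $r_0$.

For (3), injectivity, compactness, and the choice of $r_0$ show that for small $r$, the condition $\hat f(q)\in B_r(\hat f(p))$ implies $d(p,q)\leq\Lambda r$. Both inequalities in (\ref{flat}) then follow from (\ref{affine}), applied at a fixed multiple of the scale $r$.
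\end{proof}

Fix a weak immersion $f_0$ and an injective lift $\hat f_0$, and put $X=\hat f_0(M)$. Every continuous map $g$ that is uniformly close to $f_0$ has a lift $\hat g$ that is equally close to $\hat f_0$.

We identify integral $2$-varifolds with their weight measures. If $\mu$ has generalized mean curvature $\vec H\in L^2(\mu)$, Simon's monotonicity formula (\cite{Si2}; see also the appendix of \cite{KS2}) says that
\begin{equation}\label{mono}
\gamma_\mu(x,\sigma)=\frac{\mu(B_\sigma(x))}{\sigma^2}+\frac1{16}\int_{B_\sigma(x)}|\vec H|^2d\mu+\frac1{2\sigma^2}\int_{B_\sigma(x)}\langle y-x,\vec H\rangle\,d\mu(y)
\end{equation}
is non-decreasing in $\sigma$. As $\sigma\to0$ it tends to $\pi\Theta_\mu(x)$, where the density $\Theta_\mu$ is at least one on the support of $\mu$.

We use three consequences, each obtained by applying the Cauchy--Schwarz inequality to the last term:
\begin{itemize}
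\item bounds on the area and the energy give an upper bound for all area ratios;
\item area ratios at points of the support are bounded below wherever $\int|\vec H|^2$ is small;
\item $\W(f_0)\geq4\pi$.
\end{itemize}
Allard's compactness and regularity theorems and the constancy theorem can be found in \cite{Si1}.

\begin{lem}\label{blowup}
Let $g_i$ be weak immersions converging uniformly to $f_0$, and suppose that $\W(g_i)\to\W(f_0)+e$ with $e<4\pi$. Put $X_i=\hat g_i(M)$. Then $e\geq0$, and $\hat g_i$ is injective for large $i$. Moreover, if $x_i\in X_i$ and $r_i\to0$, then
\begin{equation}\label{conc}
\limsup_{i\to\infty}\frac14\int_{X_i\cap B_{\lambda r_i}(x_i)}|\vec H|^2\leq e\qquad\forall\,\lambda>0,
\end{equation}
and a subsequence of $r_i^{-1}(X_i-x_i)$ converges to an integral varifold $\mu_\infty$ with
\begin{equation}\label{ratio}
\limsup_{\lambda\to\infty}\frac{\mu_\infty(B_\lambda)}{\pi\lambda^2}\leq1+\frac e{4\pi}.
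\end{equation}
\end{lem}

\begin{proof}
It suffices to argue along subsequences. Let $\mu_i$ and $\mu_0$ be the varifolds of $\hat g_i$ and $\hat f_0$.

\textbf{Step 1.} We show that every integral varifold $\mu$ supported in $X$ with $\vec H\in L^2(\mu)$ is an integer multiple of $\mu_0$. Rescale $\mu$ about any points of $X$ by any factors tending to infinity. By Lemma \ref{lift}(3), a subsequence converges to a stationary integral varifold supported in a plane. By the constancy theorem, the limit is an integer multiple of that plane.

It follows that for small $r$ the ratio $\mu(B_r(x))/(\pi r^2)$ is uniformly close to an integer. The same compactness argument shows that this integer is unchanged when $x$ moves in $X$ by at most $r$, or when $r$ is decreased by a factor of at most two. Since $X$ is connected, $\Theta_\mu$ equals a fixed integer $m$ everywhere on $X$. Thus $\mu=m\mu_0$. In particular $\Theta_{\mu_0}=1$ at every point of $X$.

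\textbf{Step 2.} The identity $2\,\mathrm{Area}(g_i)=-\int\langle\vec H,g_i\rangle$ shows that the areas are bounded. We may therefore assume that $\mu_i\to\mu$, and that the push-forwards under $\hat g_i$ of the measures $|\vec H|^2d\mu_{g_i}$ converge to a measure $\nu$. The total mass of $\nu$ is $4\W(f_0)+4e$.

The limit $\mu$ is integral and supported in $X$, and $|\vec H|^2\mu\leq\nu$. The lower bound on area ratios, used near a point of $X$ that is not an atom of $\nu$, shows that $\mu\neq0$. By Step 1, $\mu=m\mu_0$ with $m\geq1$, and
\[
m\W(f_0)\leq\W(f_0)+e<2\W(f_0).
\]
Hence $m=1$ and $e\geq0$. Since $\nu\geq|\vec H|^2\mu_0$, each atom of $\nu$ has mass at most $4e$. This gives (\ref{conc}).

\textbf{Step 3.} Let $x_i\in X_i$ converge to $x\in X$, and let $\sigma_i\to0$. For almost every small $\sigma$, the first and last terms of $\gamma_{\mu_i}(x_i,\sigma)$ converge to those of $\gamma_{\mu_0}(x,\sigma)$. The upper limit of the middle term is at most $\frac1{16}\nu(\overline B_\sigma(x))$. Using monotonicity and then letting $\sigma\to0$, we find
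\begin{equation}\label{gamma}
\limsup_{i\to\infty}\gamma_{\mu_i}(x_i,\sigma_i)\leq\pi\Theta_{\mu_0}(x)+\frac{\nu(\{x\})}{16}\leq\pi+\frac e4<2\pi .
\end{equation}
The density of $\mu_i$ at a point is at least the number of its preimages. So $\hat g_i$ is injective for large $i$.

The bounds on area ratios and energy give the limit $\mu_\infty$. Taking $\sigma_i=\lambda r_i$ in (\ref{gamma}), we get $\gamma_{\mu_\infty}(0,\lambda)\leq\pi+\frac e4$ for almost every $\lambda$. The last term of $\gamma_{\mu_\infty}(0,\lambda)$ tends to zero as $\lambda\to\infty$, because $\vec H\in L^2(\mu_\infty)$ and the area ratios are bounded. This proves (\ref{ratio}).
\end{proof}

When no energy is gained, the limit $\mu_\infty$ can only be a plane.

\begin{cor}\label{uniform}
Given $\epsilon>0$, there are $R,\beta>0$, depending also on $\hat f_0$, for which the following holds. If $g$ is a weak immersion with $\|g-f_0\|_{L^\infty}<\beta$ and $\W(g)<\W(f_0)+\beta$, then $\hat g$ is injective and $\hat g(M)$ is $(\epsilon,R)$-flat.
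\end{cor}

\begin{proof}
Otherwise there are counterexamples $g_i$ for $R=\beta=1/i$. After passing to a subsequence, Lemma \ref{blowup} applies with $e=0$. So $\hat g_i$ is injective for large $i$, and (\ref{flat}) must fail in some ball $B_{r_i}(x_i)$ with $r_i\to0$.

By (\ref{conc}), the limit $\mu_\infty$ is stationary. By the lower bound on area ratios, the sets $r_i^{-1}(X_i-x_i)$ converge locally in the Hausdorff sense to its support, which contains the origin. By (\ref{ratio}) and monotonicity, $\mu_\infty$ is a cone of density one, so it is a plane by Allard's regularity theorem. Thus (\ref{flat}) does hold in $B_{r_i}(x_i)$ for large $i$, a contradiction.
\end{proof}

\section{Well-Posedness and Asymptotic Self-Similarity}\label{S5}

We now prove the theorems stated in the introduction. We begin with Theorem \ref{reif}, on which the other two depend.

\begin{proof}[Proof of Theorem \ref{reif}]
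Put $c=1/(16L)$, and let $\epsilon_0\leq\epsilon_1$ be small. Take $r_j\searrow0$, and let $X_j=X^{r_j}$ be given by Lemma \ref{smoothing}. Proposition \ref{smoothdata} provides embedded flows $\Sigma^j_t$ starting from $X_j$ on $[0,T]$. They satisfy (\ref{est}) relative to $X_j$ and are $\frac\delta2$-tame over $X_j$. As $d_H(X_j,X)\leq C\epsilon r_j\leq\frac\delta2r_j$, they are $\delta$-tame over $X$ on $[r_j^4,T]$.

By Corollary \ref{two}, on each compact subinterval of $(0,T]$ the sets $\Sigma_t^j$ form a Cauchy sequence for $d_H$, and their sheets form Cauchy sequences in every $C^k$. The limits $\Sigma_t$ are complete embedded submanifolds that move with normal velocity $\vec V$ and satisfy (\ref{est}). Following the normal velocity parametrizes them as a solution of Eq. (\ref{flow}). For small $\epsilon_0$ this flow is $\frac\delta2$-tame over $X$. If $X$ is smooth and closed, the flow coincides with the classical solution by Proposition \ref{smoothdata} and Corollary \ref{two}(3). This proves (1).

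A flow as in (2) has $|\vec V|\leq C\kappa t^{-3/4}$. Integrating in time gives $d_H(F_t(M),X)\leq C\kappa t^{1/4}$. For small $\kappa$ the flow is therefore $\delta$-tame over $X$, and Corollary \ref{two}(3) applies. We decrease $\epsilon_0$ so that $\Sigma_t$ itself satisfies the curvature condition in (2).

For (3), put $s=(2h/\delta)^4$. If $t\leq s$, then $d_H(\Sigma_t,\Sigma_t')\leq h+\delta t^{1/4}\leq3h$. On $[s,T]$ both flows are $\delta$-tame over $X$. Parts (1) and (2) of Corollary \ref{two} then give the remaining estimate and the smooth convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{selfsim}]
Condition (\ref{flat}) passes to local Hausdorff limits, so $\mathcal C$ is $(\epsilon_0,\infty)$-flat. Its flow $\Gamma_t$ and the rescaled flows $\lambda^{-1}\Gamma_{\lambda^4t}$ are all $\delta$-tame over $\mathcal C$. They coincide by Corollary \ref{two}(3). Hence $\Gamma_t=t^{1/4}\Gamma$ with $\Gamma=\Gamma_1$.

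The flows $\lambda^{-1}\Sigma_{\lambda^4t}$ are $\delta$-tame over $\lambda^{-1}X$, and they have a single sheet at each point. By (\ref{schauder}), every sequence $\lambda_i\to\infty$ has a subsequence along which they converge locally smoothly to a flow that is $\delta$-tame over $\mathcal C$. This limit must be $\Gamma_t$. Evaluating at $t=1$ gives the convergence. The rate follows from Theorem \ref{reif}(3).
\end{proof}

For the case $N=3$ of Theorem \ref{main}(2) we need two results on Willmore surfaces, that is, smooth surfaces on which $\vec V=0$.

\begin{itemize}
\item (Kuwert--Sch\"atzle \cite[Section 4]{KS2}.) Let $Y\subset\R^3$ be a connected, noncompact, properly embedded Willmore surface with $\int_Y|A|^2<\infty$ and
\[
\liminf_{\lambda\to\infty}\frac{\mathcal H^2(Y\cap B_\lambda)}{\pi\lambda^2}<2 .
\]
Then this ratio tends to $1$. Moreover, the inversion of $Y$ about a point outside $Y$, together with the center of inversion, is a smooth closed Willmore surface of energy $\W(Y)+4\pi$.
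\item (Bryant \cite{B}.) A Willmore sphere in $\R^3$ with energy less than $16\pi$ is round.
\end{itemize}

We use them in the same way as they are used in \cite{KS2} to exclude singularities of flows of spheres.

\begin{proof}[Proof of Theorem \ref{main}]
Fix an injective lift $\hat f_0$ with image $X$. Let $R$ be given by Corollary \ref{uniform} for $\epsilon=\epsilon_0$. Then $X$ is $(\epsilon_0,R)$-flat. Let $\{\Sigma_t\}_{0<t\leq T}$ be its flow, where $T=(cR)^4$.

\textbf{Step 1: existence.} Let $g_i$ be the smooth immersions of Lemma \ref{lift}(1). For large $i$, the lift $\hat g_i$ is an embedding with $(\epsilon_0,R)$-flat image $X_i$, and $d_H(X_i,X)\to0$. By Theorem \ref{reif}, the classical flows $\Sigma_t^i$ of $X_i$ exist on $[0,T]$, and they converge smoothly to $\Sigma_t$ for each $t>0$. By (\ref{energy}),
\[
\W(\Sigma_t)=\lim_{i\to\infty}\W(\Sigma_t^i)\leq\lim_{i\to\infty}\W(g_i)=\W(f_0).
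\]

Along these flows $|\vec V|\leq Ct^{-3/4}$, so points move by at most $Ct^{1/4}$ up to time $t$. Given $t$, take $i$ large and compose $\hat g_i$ with the flow map $X_i\to\Sigma_t^i$ and with the nearest point projection $\Sigma^i_t\to\Sigma_t$. This gives a diffeomorphism $\psi_t:M\to\Sigma_t$ within $Ct^{1/4}$ of $\hat f_0$.

Let $\Phi_t:\Sigma_T\to\Sigma_t$ be the flow map, and define $f_t=\Pi\circ\Phi_t\circ\psi_T$. This is a smooth Willmore flow. Each $f_t$ is a reparametrization of $\Pi\circ\psi_t$, so the flow attains $f_0$. The inequality $e\geq0$ in Lemma \ref{blowup} shows that $\W(f_t)\to\W(f_0)$. This proves (1).

\textbf{Step 2: uniform flatness of a competitor.} Let $\tilde f_t$ be as in (2), and put $e=\lim_{t\to0}\W(\tilde f_t)-\W(f_0)$. Choose $s_i\to0$ and diffeomorphisms $\varphi_i$ such that $g_i=\tilde f_{s_i}\circ\varphi_i$ converges uniformly to $f_0$. By Lemma \ref{blowup}, $X_i=\hat g_i(M)$ is a smooth embedded surface for large $i$. We claim that along a subsequence the $X_i$ are $(\epsilon_0,R')$-flat for a fixed $R'>0$. If $e\leq0$, this is Corollary \ref{uniform}.

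Suppose that $N=3$, that $e<4\pi$, and that the claim is false. Each $X_i$ is flat at sufficiently small scales. So there are $r_i\to0$ such that $X_i$ is $(\epsilon_0,r_i)$-flat but not $(\epsilon_0,2r_i)$-flat. Let $x_i\in X_i$ be the center of a ball, with radius in $(r_i,2r_i]$, in which (\ref{flat}) fails. A subsequence of $r_i^{-1}(X_i-x_i)$ converges locally in the Hausdorff sense to a closed set $Y\subset\R^3$, and $Y$ is not a plane.

By Theorem \ref{reif} and classical uniqueness, the flow of $X_i$ is a lift of $\tilde f_{s_i+t}\circ\varphi_i$ for $t\leq(cr_i)^4$. Rescale these flows by $r_i^{-1}$ about $x_i$. By Lemma \ref{sheets} and (\ref{schauder}), a subsequence converges locally smoothly to a flow of properly embedded surfaces $Y_t$, $0<t\leq c^4$, with $d_H(Y_t,Y)\leq Ct^{1/4}$. The integral $\iint|\vec V|^2d\mu\,dt$ is scale invariant. By (\ref{energy}), its value on the $i$th flow is
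\[
2\big(\W(\tilde f_{s_i})-\W(\tilde f_{s_i+(cr_i)^4})\big),
\]
which tends to zero. So $Y_t$ is static, and $Y=Y_t$ is a smooth Willmore surface.

The immersions $g_i'=\tilde f_{s_i+(cr_i)^4}\circ\varphi_i$ are within $Cr_i$ of $g_i$, so Lemma \ref{blowup} applies to them too. We use it at points within $Cr_i$ of $x_i$. It gives $\W(Y)\leq e<4\pi$, and it shows that the area ratio of $Y$ at infinity is less than $2$. The Gauss--Bonnet formula $\int_M|A|^2=4\W-4\pi\chi(M)$ gives $\int_Y|A|^2<\infty$.

Since $\W(Y)<4\pi$, no component of $Y$ is compact. By the theorem of Kuwert and Sch\"atzle, each component has area ratio $1$ at infinity. Hence $Y$ is connected, and it inverts to a closed Willmore surface $\bar Y$ with $\W(\bar Y)<8\pi$.

Every compact subdomain of $Y$ is diffeomorphic, for large $i$, to a domain in $M$ that $\hat g_i'$ maps into a ball of radius $o(1)$. As $\hat g'_i$ converges uniformly to the embedding $\hat f_0$, this domain lies in a disc in $M$. So $\bar Y$ is a sphere, and it is round by Bryant's theorem. Then $Y$ is a plane, a contradiction. The claim is proved.

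\textbf{Step 3: uniqueness.} We may assume that $R'\leq R$. Fix $0<t<\min\{(cR')^4,\tilde T\}$. For large $i$, Theorem \ref{reif} and classical uniqueness show that $\tilde f_{s_i+t}$ lifts to a diffeomorphism of $M$ onto $\Sigma_t^i$, the time $t$ slice of the flow of $X_i$. Moreover, $\Sigma^i_t\to\Sigma_t$ smoothly.

Composing with the nearest point projection, we obtain diffeomorphisms $\chi_i:M\to\Sigma_t$ such that $\Pi\circ\chi_i\to\tilde f_t$ uniformly. With respect to the metric induced by $\tilde f_t$, their bi-Lipschitz constants tend to $1$. A subsequence converges to an isometry $\chi:M\to\Sigma_t$, which is smooth and satisfies $\Pi\circ\chi=\tilde f_t$. Thus $\tilde f_t$ is a reparametrization of $f_t$ for all small $t$. Classical uniqueness extends this to all later times, which proves (2).

\textbf{Step 4: continuous dependence.} Let $g_i$ be as in (3). By Corollary \ref{uniform}, for large $i$ the map $\hat g_i$ is an injective lift of $g_i$ with $(\epsilon_0,R)$-flat image $X_i$. Apply Step 1 to this lift. Together with Theorem \ref{reif}(2), it shows that the flow of $X_i$ projects under $\Pi$ to a Willmore flow that attains $g_i$ and has energy at most $\W(g_i)$. By (2), this is the flow of $g_i$. It exists on $(0,T]$, and it converges smoothly to $f_t$, up to reparametrization, by Theorem \ref{reif}(3).
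\end{proof}

\end{document}
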